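\documentclass[12pt]{amsart}

\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fs}{\mathfrak{s}}

\begin{document}

\title[Conjugacies of Three-Dimensional Anosov Flows]{Smoothness of
  Conjugacies for Three-Dimensional Anosov Flows including Dissipative
  Flows and Results on the Regularity of the Strong Foliations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
  By the Liv\v{s}ic theorem, two orbit equivalent transitive Anosov
  flows whose periods agree are conjugate by a homeomorphism. We show
  that for $C^\infty$ flows in dimension three this homeomorphism is a
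  $C^\infty$ diffeomorphism, unless the flows are constant roof
  suspensions or each has a $C^\infty$ weak foliation. In particular,
  on a hyperbolic three-manifold every conjugacy is smooth.

  The same method describes the dissipative flows with a Lipschitz
  strong foliation, and the flows for which a conjugacy exchanges the
  two SRB measures. This answers, in the $C^\infty$ category,
  questions of Gogolev, Leguil and Rodriguez Hertz.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the regularity of the homeomorphisms $h$ that
satisfy
\begin{equation}\label{eq:conj}
  h\circ\varphi^t=\bar\varphi^t\circ h \qquad (t\in\R),
\end{equation}
where $\varphi$ and $\bar\varphi$ are $C^\infty$ transitive Anosov
flows on closed three-manifolds. The definitions are collected in
Section~\ref{sec:prelim}. We call such an $h$ a \emph{conjugacy}. Note
that it preserves time.

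The existence of $h$ is a cohomological matter. By the Liv\v{s}ic
theorem \cite{Livsic72}, an orbit equivalence can be corrected to a
conjugacy exactly when corresponding periodic orbits have equal
periods. If $h$ is differentiable then the multipliers of these orbits
agree as well, and in dimension three this second condition is
sufficient for smoothness \cite{LlaveM88,Pollicott88,Llave92}. The
problem we consider is to decide when the periods alone force $h$ to
be smooth.

They do not always do so. The suspensions of two nearby Anosov
diffeomorphisms of $\T^2$ with the same constant roof are conjugate,
whatever their multipliers. Further examples come from the
quasi-Fuchsian flows of Ghys \cite{Ghys92}. On the positive side,
contact flows were treated in \cite{FeldmanO87}. It was shown in
\cite{GRH22} that constant roof suspensions are the only exception
when both flows preserve volume.

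A typical Anosov flow preserves no volume. The main work on this case
is by Gogolev, Leguil and Rodriguez Hertz \cite{GLRH25}. They prove
that either $h$ is smooth, or $h$ exchanges the positive and negative
SRB measures, or one of the four strong foliations is $C^1$. From this
they obtain local rigidity for an open and dense set of flows. They
leave open when the last two alternatives occur, and ask three
questions \cite[Questions 2.7--2.9]{GLRH25}. Does a generic flow admit
no conjugacy that exchanges the SRB measures? Which flows do admit
one? Which flows have a $C^1$ strong stable foliation? Some partial
results on conjugacies of flows with such a foliation are in
\cite{GuS26}. For volume preserving flows the regularity of the
invariant bundles has long been understood
\cite{HurderK90,FoulonH03}.

We show that all the exceptions are of algebraic origin.
Theorem~\ref{thm:strong} says that if a dissipative flow is not a
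constant roof suspension and has a Lipschitz strong stable foliation,
then this foliation is $C^\infty$. Theorem~\ref{thm:swap} says that a
conjugacy of dissipative flows can exchange the SRB measures only if
both weak foliations, or one strong foliation, are $C^\infty$. In both
theorems the periods are determined by the multipliers and the
homology classes, up to finitely many parameters. The main result,
Theorem~\ref{thm:main}, lists the cases in which a conjugacy is not
smooth. It follows that \emph{every conjugacy is smooth unless the
  manifold is finitely covered by a circle bundle or a torus bundle}.
It also follows that, on any three-manifold, the flows in an open and
dense set are rigid among all Anosov flows, not only among nearby
ones. The questions in \cite{GLRH25} are also posed for flows of
finite smoothness, which we do not treat.

The method has a parallel in the proof of the Liv\v{s}ic theorem by de la
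Llave and Windsor \cite{LlaveW10}. They compare a cocycle along an
orbit and along a nearby periodic orbit by passing through a
``messenger'' point, which lies on the stable manifold of one and the
unstable manifold of the other. The discrepancy splits into a forward
part and a backward part, each involving only orbits that converge,
and they bound the two parts. Here we compute two analogous parts.
Their leading terms are the templates of \cite{TsujiiZ23,GLRH25}. The
next term involves the slopes of the weak foliations at the messenger
point, and it is this term that forces the foliations to be smooth. As
in the construction of conformal structures in \cite{LlaveW10}, what
is known at one place is then propagated along a dense set. This needs
a condition that hyperbolicity dominates the growth of a cocycle,
which for us always holds after taking enough derivatives.

Asymptotic expansions near a periodic orbit are also the main tool in
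\cite{GRH22,GLRH25}, and expansions of higher order for volume
preserving flows appear in \cite{Gogolev26}. In the case that $h$
exchanges the SRB measures, our local computation leaves one constant
undetermined. We show that it vanishes by regarding the SRB measures
as closed currents and studying their homology classes, a point of
view that is used for dissipative flows in \cite{CekicP22}.

\section{Some preliminaries on Anosov flows}\label{sec:prelim}

\subsection{Definitions}

\begin{defn}
  A flow $\varphi^t$ with generator $X$ on a closed connected manifold
  $M$ is Anosov if there is an invariant splitting $TM=E^s\oplus\R
  X\oplus E^u$ such that $D\varphi^t|_{E^s}$ and
  $D\varphi^{-t}|_{E^u}$ tend to zero exponentially as $t\to+\infty$.
  It is dissipative if it preserves no smooth volume.
\end{defn}

From now on \emph{flow} means a $C^\infty$ transitive Anosov flow on a
closed connected three-manifold, and \emph{smooth} means $C^\infty$.
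Objects attached to the second flow in \eqref{eq:conj} carry a bar. A
conjugacy is H\"older, and we use it without comment to transport
functions, measures and cohomology classes. Every statement below has
a counterpart obtained by reversing time. For the standard facts
recalled in this section see \cite{KatokH95,FisherH19}.

\subsection{Invariant foliations}

The bundles $E^s$, $E^u$, $E^{cs}=E^s\oplus\R X$ and
$E^{cu}=E^u\oplus\R X$ are tangent to the strong foliations $W^s,W^u$
and the weak foliations $W^{cs},W^{cu}$. Every weak leaf is dense. An
object is \emph{smooth along} a foliation if its derivatives of all
orders along the leaves exist and are continuous on $M$. The bundles
$E^s$ and $E^{cs}$ are smooth along $W^{cs}$. In dimension three
$E^{cs}$ is $C^1$ \cite{Hasselblatt94}. By Journ\'e's lemma
\cite{Journe88}, a function that is smooth along $W^{cs}$ and along
$W^u$ is smooth.

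When $E^u$ is oriented, the unstable leaves have \emph{affine
  parameters} \cite{KatokL91}. These are smooth oriented
parametrizations $\Phi_z:\R\to W^u(z)$, with $\Phi_z(0)=z$ and
$|\Phi_z'(0)|=1$, that depend continuously on $z$ together with all
their derivatives and satisfy
\begin{equation}\label{eq:affine}
  \varphi^t\Phi_z(x)=\Phi_{\varphi^tz}\bigl(\lambda_t(z)x\bigr),
  \qquad \lambda_t(z)=\|D\varphi^t|_{E^u_z}\|.
\end{equation}
Two such parametrizations of one leaf differ by an affine map.

\subsection{Cocycles and SRB measures}

For H\"older functions we write $Q_1\sim Q_2$ if their integrals over
every periodic orbit agree. By the Liv\v{s}ic theorem this means
$Q_1-Q_2=Xf$ with $f$ H\"older. If $Q_1-Q_2$ is smooth along a weak
foliation then so is $f$ \cite{LlaveMM86}.

Let $J^u$ be the infinitesimal rate of expansion of $TM/E^{cs}$, and
$J^s$ the infinitesimal rate of contraction of $TM/E^{cu}$, for a
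smooth metric. These functions are $C^1$, they have positive averages
for all invariant measures, and $J^u-J^s\sim\dv X$. The function $J^u$
is smooth along $W^{cs}$, and $J^s$ is smooth along $W^{cu}$.

The SRB measures $m^+$ and $m^-$ are the equilibrium states of $-J^u$
and $-J^s$, and both pressures are zero \cite{BowenR75}. Two H\"older
functions of zero pressure have the same equilibrium state only if
they are cohomologous. On every unstable leaf, Lebesgue almost every
point is forward generic for $m^+$. The flow is dissipative exactly
when $J^u\not\sim J^s$, and then
\begin{equation}\label{eq:signs}
  \int\dv X\,dm^+<0<\int\dv X\,dm^-.
\end{equation}
Since pressure is strictly monotone, for real $c$ and integers
$i,j\ge0$,
\begin{equation}\label{eq:pressure}
  J^u\sim cJ^s\ \Longrightarrow\ c=1,\qquad
  J^u\sim i\bar J^u+j\bar J^s\ \Longrightarrow\ i+j=1.
\end{equation}
We say that $h$ \emph{exchanges the SRB measures} if $m^\pm=\bar
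m^\mp$. This is the same as $J^u\sim\bar J^s$ and $J^s\sim\bar J^u$.

The letter $\omega$ always denotes a smooth closed one-form. The flow
has a global section if and only if some $\omega(X)$ has positive
average for all invariant measures \cite{Schwartzman57}. In that case
$M$ is the mapping torus of a hyperbolic automorphism of $\T^2$, so
$\dim H^1(M,\R)=1$. Consequently $\varphi$ is a constant roof
suspension if and only if $1\sim\omega(X)$ for some $\omega$. This
property is preserved by conjugacies.

We will use the following known results.

\begin{theorem}\label{thm:known}
  Let $h$ be a conjugacy between two flows.
  \begin{itemize}
  \item[a)] \cite{LlaveM88,Pollicott88,Llave92} If $J^u\sim\bar J^u$,
    then $h$ and $h^{-1}$ are smooth along the unstable foliations. If
    also $J^s\sim\bar J^s$, then $h$ is a smooth diffeomorphism.
  \item[b)] \cite{GRH22} If both flows preserve volume, then $h$ is a
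    smooth diffeomorphism or both are constant roof suspensions.
  \item[c)] \cite{FoulonH03} If $\varphi$ preserves volume, then
    $E^s\oplus E^u$ is Zygmund, hence H\"older of every exponent less
    than one.
  \item[d)] \cite{Ghys93,Barbot95} If a weak foliation of $\varphi$ is
    smooth then, up to finite covers, $\varphi$ is orbit equivalent to
    a suspension or to the geodesic flow of a hyperbolic surface.
  \end{itemize}
\end{theorem}

The hypotheses of our theorems lift to finite regular covers. The
conclusions descend, the cohomological ones by averaging over the deck
group. In the proofs we therefore assume that $E^s$ and $E^u$ are
oriented for both flows.

\section{The one-form associated to a cocycle}

\subsection{The messenger point}

For $Q\in C^1(M)$ define a continuous one-form $\theta_Q$ by
$\theta_Q(X)=Q$ and
\begin{align*}
  \theta_Q(e)&=-\int_0^\infty dQ(D\varphi^te)\,dt && (e\in E^s),\\
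  \theta_Q(e)&=\int_{-\infty}^0 dQ(D\varphi^te)\,dt && (e\in E^u).
\end{align*}
It is the only continuous one-form with $\theta_Q(X)=Q$ and
\begin{equation}\label{eq:theta}
  (\varphi^t)^*\theta_Q-\theta_Q=d\int_0^tQ\circ\varphi^{t'}\,dt',
\end{equation}
and the same uniqueness holds for its restriction to $E^{cs}$. Thus
$\theta_{\omega(X)}=\omega$, and $\theta_1$ has kernel $E^s\oplus
E^u$. If $Q$ is smooth along $W^{cs}$ then so is
$\theta_Q|_{E^{cs}}$, by differentiating under the integral.

Take a flow box $\Sigma\times I$ with smooth coordinates
$(\xi,\eta,t)$ in which $X=\partial_t$. The weak foliations cut
$\Sigma$ in \emph{stable} and \emph{unstable curves}. We arrange that
they are tangent to
\[
  D_s=s\,\partial_\xi+\partial_\eta,\qquad
  D_u=\partial_\xi+r\,\partial_\eta,
\]
where $r$ and $s$ are small $C^1$ functions. Let $\xi=\sigma(x,\eta)$
be the stable curve through $(x,0)$, and $\eta=\upsilon(y,\xi)$ the
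unstable curve through $(0,y)$. They meet at the \emph{messenger
  point} $(\xi_*,\eta_*)$. Labelling this point by $(x,y)$ gives $C^1$
coordinates on $\Sigma$.

If $G$ is a $C^1$ function on the box with $XG=Q$, then by
\eqref{eq:theta} the form $\vartheta=\theta_Q-dG$ comes from a form on
$\Sigma$. Let $\Delta_Q(x,y)$ be the integral of $\vartheta$ around
the rectangle $[0,x]\times[0,y]$ of these coordinates. It is also the
integral of $\theta_Q$ over a loop made of strong stable arcs, strong
unstable arcs and one orbit segment. Over a stable arc from $z_1$ to
$z_2$ the integral of $\theta_Q$ is
\[
  \int_0^\infty\bigl[Q(\varphi^tz_1)-Q(\varphi^tz_2)\bigr]\,dt,
\]
and unstable arcs give a similar expression in backward time. So
$\Delta_Q$ is a periodic cycle functional in the sense of
\cite{KatokK96}. It depends only on the cohomology class of $Q$, and
it is preserved by conjugacies. The function $\Delta_1$ is the usual
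temporal distance.

\begin{lemma}\label{lem:jac}
  For $Q=J^u$ we can choose $G$ so that
  \begin{equation}\label{eq:jac}
    \vartheta(D_s)=\partial_\xi s=\frac{D_us-r\,D_ss}{1-rs}.
  \end{equation}
  Moreover $\partial_x\sigma$ is smooth along stable curves, and
  $D_ss$ is $C^1$.
\end{lemma}

\begin{proof}
  Let $\zeta$ be a unit one-form with kernel $E^{cs}$, so that
  $(\varphi^t)^*\zeta=\exp(\int_0^tJ^u)\,\zeta$. With a suitable
  choice of signs we may write
  \[
    \zeta=e^G(d\xi-s\,d\eta)=e^G\,\partial_x\sigma\;dx.
  \]
  Then $G$ is $C^1$ and smooth along $W^{cs}$, and $XG=J^u$. The
  differential of $G+\log\partial_x\sigma$ along weak stable leaves
  does not depend on the flow box and satisfies \eqref{eq:theta}. So
  it equals $\theta_{J^u}|_{E^{cs}}$. This shows that
  $\partial_x\sigma$ is smooth along stable curves and that
  $\vartheta(D_s)=\partial_\eta\log\partial_x\sigma$. The last
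  quantity is $\partial_\xi s$, because
  $\partial_\eta\sigma=s(\sigma,\eta)$. The second equality in
  \eqref{eq:jac} is $D_u-rD_s=(1-rs)\partial_\xi$. Finally, writing
  $\sigma(x,\eta)=\sigma(0,\eta)+\int_0^x\partial_x\sigma$ shows that
  $D_ss=\partial_\eta^2\sigma$ is $C^1$.
\end{proof}

\subsection{Curvature and SRB measures}

For $g\in C^\infty(M)$ choose a smooth one-form $\gamma$ with
$\gamma(X)=g$ and put
\[
  K_Q(g)=\int_M\theta_Q\wedge d\gamma .
\]
If $\gamma$ is supported in a flow box, integration by parts removes
$dG$ and the derivatives in $t$, and leaves
\begin{equation}\label{eq:Klocal}
  K_Q(g)=\pm\int\bigl[\vartheta(\partial_x)\,\partial_yg
  -\vartheta(\partial_y)\,\partial_xg\bigr]\,dx\,dy\,dt .
\end{equation}
So $K_Q(g)$ does not depend on $\gamma$. The distribution $K_Q$ is
linear in $Q$, and
\begin{equation}\label{eq:exact}
  K_Q\bigl(\omega(X)\bigr)=0\quad\text{for every closed }\omega .
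\end{equation}
Taking $\omega$ exact shows that $K_Q$ is invariant under the flow. If
$K_Q=0$ then $\theta_Q$ is closed as a current, so
$\theta_Q=\omega+df$ with $f\in C^1$. Hence
\begin{equation}\label{eq:flat}
  K_Q=0\quad\Longrightarrow\quad
  \Delta_Q=0\ \text{ and }\ Q\sim\omega(X)\text{ for some }\omega .
\end{equation}

Let $\ell$ be arc length on the unstable leaves of $\varphi$, and
$\bar\ell$ the pull-back by $h$ of arc length for $\bar\varphi$. For
$\rho=\ell$ or $\rho=\ell+\bar\ell$, we call a continuous function
\emph{$\rho$-Lipschitz} if its increment over any short unstable arc
is at most a constant times the $\rho$-measure of the arc. The same
term applies on $\Sigma$, by projecting along the flow. Sums and
products of such functions are again $\rho$-Lipschitz.

\begin{lemma}\label{lem:srb}
  Let $Q\in C^1(M)$. Suppose that $M$ is covered by flow boxes in each
  of which, for some $G$, the function $\vartheta(D_s)$ is
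  $\rho$-Lipschitz.
  \begin{itemize}
  \item[a)] If $\rho=\ell$, then $K_Q\in\R m^+$.
  \item[b)] If $\rho=\ell+\bar\ell$ and $h$ exchanges the SRB
    measures, then $K_Q\in\R m^++\R m^-$.
  \end{itemize}
\end{lemma}

\begin{proof}
  We have $\partial_y=D_s/dy(D_s)$. The form $dy$ is smooth along
  unstable curves, by Lemma~\ref{lem:jac} with time reversed, and $s$
  is $C^1$. So $\vartheta(\partial_y)$ is $\rho$-Lipschitz. Use a
  partition of unity, and integrate the second term of
  \eqref{eq:Klocal} by parts in $x$. We obtain
  \[
    K_Q(g)=\int g\,d\varrho+\int Yg\;d\mathrm{vol},
  \]
  where $Y$ is a bounded section of $E^{cs}$ and $\varrho$ is a finite
  signed measure. This measure is an integral of measures on curves in
  weak unstable leaves, each absolutely continuous with respect to
  $\rho$. Now $\ell$-almost every point is forward generic for $m^+$.
  In case b), $\bar\ell$-almost every point is forward generic for
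  $\bar m^+=m^-$.

  Replace $g$ by $g_t=t^{-1}\int_0^tg\circ\varphi^{t'}dt'$. This does
  not change $K_Q(g)$. As $t\to\infty$ we have $Yg_t=O(1/t)$, since
  $E^s$ is contracted and $Xg_t=(g\circ\varphi^t-g)/t$. By dominated
  convergence $\int g_t\,d\varrho$ tends to $c_+m^+(g)+c_-m^-(g)$,
  where $c_\pm$ do not depend on $g$, and $c_-=0$ in case a).
\end{proof}

\section{Expansions at a periodic orbit}\label{sec:expansions}

In this section $\varphi$ is dissipative and $h$ is a conjugacy to a
flow $\bar\varphi$. When only one flow is under discussion we take
$\bar\varphi=\varphi$.

\subsection{Choice of the orbit and of local coordinates}

Write the multipliers at a periodic point $p$ as $e^\alpha$ and
$e^{-\beta}$, and those at $h(p)$ as $e^{\bar\alpha}$ and
$e^{-\bar\beta}$. These four exponents are the integrals of
$J^u,J^s,\bar J^u,\bar J^s$ over the orbit. Their ratios are bounded
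by a constant $C_0\ge1$ independent of $p$. Fix an integer
$N\ge10C_0$.

\begin{defn}
  The point $p$ is good if every linear relation between
  $\alpha,\beta,\bar\alpha,\bar\beta$ that holds at $p$, and has
  integer coefficients of size at most $C_0N$, holds at all periodic
  points.
\end{defn}

The averages of $(J^u,J^s,\bar J^u,\bar J^s)$ over invariant
probability measures form a convex set $\mathcal C\subset\R^4$. The
averages over periodic orbits are dense in it \cite{Sigmund72}. A
hyperplane that does not contain $\mathcal C$ is nowhere dense in it,
and we exclude finitely many hyperplanes. So \emph{the averages over
  good orbits are dense in $\mathcal C$.} By \eqref{eq:pressure}, at a
good point $i\alpha\neq j\beta$ for $1\le i,j\le C_0N$. Hence any
resonance $i\alpha=j\beta$ with $i,j\geq1$ has $i,j>N$.

Fix a good point $p$, a transversal $\Sigma$ at $p$, and the return
map $F$. We write $O(\xi^k\eta^k)$ for $\xi^k\eta^k$ times a bounded
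function.

\begin{lemma}\label{lem:chart}
  There are smooth coordinates on $\Sigma$ in which
  \[
    F(\xi,\eta)=(e^\alpha\xi,e^{-\beta}\eta)
    +\xi^N\eta^N\cdot(\text{a smooth map}).
  \]
  Let $Q$ be smooth, and let $q$ be its integral along orbits from
  $\Sigma$ until their return. There is a smooth $g$ such that
  $q-q(0)-g\circ F+g$ is a smooth multiple of $\xi^N\eta^N$.
\end{lemma}

\begin{proof}
  All nonlinear resonant monomials are divisible by $\xi^N\eta^N$. The
  first claim follows from the formal normal form and the
  Sternberg--Chen theorem, by which formally conjugate smooth
  hyperbolic germs are smoothly conjugate \cite[\S6.6]{KatokH95}.

  For the second claim we may replace $F$ by its linear part. For
  $j<N$ let $q_j(\xi)$ be the coefficient of $\eta^j$ in $q-q(0)$. We
  must solve $e^{-j\beta}g_j(e^\alpha\xi)-g_j(\xi)=q_j(\xi)$. There is
  no resonance, so we can remove any finite number of Taylor terms of
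  $q_j$. After that, $g_j(\xi)=\sum_{n\ge1}e^{nj\beta}
  q_j(e^{-n\alpha}\xi)$ converges in $C^\infty$. This makes $q-q(0)$
  divisible by $\eta^N$. The same step with the variables exchanged
  keeps this property and gives divisibility by $\xi^N$.
\end{proof}

For smooth $Q$ we now take
$\vartheta=\theta_Q|_\Sigma-dg=A\,d\xi+B\,d\eta$. By
\eqref{eq:theta},
\begin{equation}\label{eq:almostinv}
  F^*\vartheta=\vartheta+O(\xi^{N-1}\eta^{N-1}).
\end{equation}
The restriction of $\vartheta$ to either axis is continuous and
invariant, so it vanishes. Let $T(x,\eta)$ be the integral of
$\vartheta$ along the stable curve from $(x,0)$ to height $\eta$. Let
$R(y,\xi)$ be its integral along the unstable curve from $(0,y)$ to
abscissa $\xi$. Then $\Delta_Q$ splits at the messenger point:
\begin{equation}\label{eq:split}
  \Delta_Q(x,y)=T(x,\eta_*)-R(y,\xi_*).
\end{equation}
Denote by $\sigma_k(x)$, $T_k(x)$, $\upsilon_k(y)$, $R_k(y)$ the
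Taylor coefficients at $0$ of $\sigma,T,\upsilon,R$ in their second
variable. We add a superscript $Q$ when needed. In particular
\[
  \sigma_1(x)=s(x,0),\quad \upsilon_1(y)=r(0,y),\quad
  T_1(x)=B(x,0),\quad R_1(y)=A(0,y).
\]
The functions $\sigma_1$ and $\upsilon_1$ are $C^1$, and $T_1^Q$,
$R_1^Q$ can be taken linear in $Q$.

The coordinate $x$ is an affine parameter on $W^u(p)$, up to scale,
since it linearizes the return map. If $\bar\varphi$ is dissipative we
choose such coordinates at $h(p)$ too. We then write $u=u(x)$ and
$v=v(y)$ for the homeomorphisms that $h$ induces on the axes.

\subsection{Weights}

Put $x_n=e^{-n\alpha}x$ and $y_n=e^{-n\beta}y$. A function $f$ has
\emph{weight} $(i,j)$ if
$f(x_n,y_n)=e^{-n(i\alpha+j\beta)}f(x,y)$. By Lemma~\ref{lem:chart}
and \eqref{eq:almostinv}, for $k\le N-2$ the weights are
\[
  \begin{array}{c|c|c|c|c|c}
    x & y & \sigma_k & \upsilon_k & T_k & R_k\\ \hline
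    (1,0)&(0,1)&(1,k)&(k,1)&(0,k)&(k,0)
  \end{array}
\]
Let $\delta_n=e^{-n\min(\alpha,\beta)}$ and
$w_0=4\max(\alpha,\beta,\bar\alpha,\bar\beta)$. At $(x_n,y_n)$ the
messenger point is $O(\delta_n)$. So replacing $\sigma,\upsilon,T,R$
by their Taylor polynomials of degree $N-2$ changes that point, and
the values and first derivatives of these functions there, by
$O(\delta_n^{N-2})=o(e^{-nw_0})$. For polynomial data the messenger
point is an analytic function of the coefficients, and these are
$O(\delta_n)$. Up to $o(e^{-nw_0})$, therefore, $\xi_*$ and $\eta_*$
are finite sums of monomials in the coefficients:
\begin{equation}\label{eq:messenger}
  \xi_*=x+\sigma_1y+\cdots,\qquad \eta_*=y+\upsilon_1x+\cdots .
\end{equation}
By iterating $\xi_*=\sigma(x,\eta_*)$ and $\eta_*=\upsilon(y,\xi_*)$
we see that the monomials of $\xi_*$ have weights $(1+2i,2j)$ with
$i,j\ge0$. Those of weight $(1,0)$ and $(1,2)$ are the ones displayed.
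The symmetric statement holds for $\eta_*$.

Substitute \eqref{eq:messenger} in \eqref{eq:split}. The monomials of
$\Delta_Q$ have weights $(2i,2j)$ with $i,j\geq0$, and the terms of
weights $(0,2)$, $(2,0)$ and $(2,2)$ are, in this order,
\begin{equation}\label{eq:expansion}
  T_1(x)\,y,\qquad -R_1(y)\,x,\qquad
  x\,T_1(x)\,\upsilon_1(y)-y\,R_1(y)\,\sigma_1(x).
\end{equation}

If a finite sum $\sum_wc_we^{-nw}$ is $o(e^{-nw_0})$, then $c_w=0$ for
all $w\le w_0$. All the weights we meet have $i\ge0$ and $j\ge-1$.
Since $p$ is good, distinct such weights with $i\alpha+j\beta\le w_0$
give distinct values of $i\alpha+j\beta$. \emph{In an identity between
  such expansions we may therefore equate the terms of each of these
  weights.}

\begin{lemma}\label{lem:vanish}
  \mbox{}
  \begin{itemize}
  \item[a)] If $Q$ is smooth and $\theta_Q$ is smooth along $W^u$,
    then $T_1^Q=0$ and $\sigma_1(x)R_1^Q(y)=0$ for all $x,y$.
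  \item[b)] If $J^u$ is cohomologous to a smooth function, then
    $\sigma_1(x)\upsilon_1(y)=0$ for all $x,y$.
  \end{itemize}
\end{lemma}

\begin{proof}
  a) At the messenger point $\partial_\eta T=As+B$ and $\partial_\xi
  R=A+Br$. Hence
  \begin{equation}\label{eq:B}
    \partial_\eta T-s\,\partial_\xi R=(1-rs)\,B,
  \end{equation}
  where $s=\partial_\eta\sigma$ and $r=\partial_\xi\upsilon$. By
  hypothesis $B$ has a Taylor expansion $\sum B_k(y)\xi^k$ along the
  unstable curve through $(0,y)$, with uniform bounds. We have
  $B_0=0$, and by \eqref{eq:almostinv} $B_k$ has weight $(k,-1)$. The
  monomials on the right of \eqref{eq:B} thus have weights
  $(2k+2i,2j-1)$ with $k\ge1$ and $i,j\ge0$. On the left, the second
  entry of every weight is positive. Comparing terms gives
  \begin{align*}
    &\text{weight }(0,1): & T_1&=0,\\
    &\text{weight }(2,-1): & 0&=B_1\,x,\\
    &\text{weight }(2,1): & -\sigma_1R_1&=B_1\,\sigma_1\,y .
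  \end{align*}
  The second line gives $B_1=0$, and then the third gives
  $\sigma_1R_1=0$.

  b) Let $J^u\sim Q$ with $Q$ smooth. There is a continuous
  nonvanishing one-form $\zeta$ with kernel $E^{cs}$ such that
  $(\varphi^t)^*\zeta=\exp(\int_0^tQ)\,\zeta$. By the regularity
  statement in the Liv\v{s}ic theorem, $\zeta$ is smooth along
  $W^{cs}$ and $\zeta|_{E^u}$ is smooth along $W^{cu}$. Take $g$ from
  Lemma~\ref{lem:chart} and put
  \[
    L^s=\log|\zeta(\partial_\xi)|-g,\qquad L^u=\log|\zeta(D_u)|-g .
  \]
  These functions are smooth along stable and unstable curves
  respectively. Since $q(0)=\alpha$, both are $F$-invariant up to
  $O(\xi^{N-1}\eta^{N-1})$. So their Taylor coefficients $L^s_k(x)$
  and $L^u_k(y)$ have weights $(0,k)$ and $(k,0)$, and $L^s_0$,
  $L^u_0$ are constants. As $\zeta$ is a multiple of $d\xi-s\,d\eta$,
  \[
    L^u-L^s=\log(1-rs).
  \]
  On the right, both entries of every weight are at least $2$, and the
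  term of weight $(2,2)$ is $-\sigma_1\upsilon_1$. The weights $(2,0)$
  and $(0,2)$ give $L^u_1=L^s_1=0$. Then the weight $(2,2)$ gives
  $-\sigma_1\upsilon_1=L^u_1\sigma_1y-L^s_1\upsilon_1x=0$.
\end{proof}

\subsection{Propagation from one leaf}

The next lemma turns information on $W^u(p)$ into information on $M$.
It rests on the fact, familiar from \cite{LlaveMM86,Llave92}, that the
flow contracts derivatives of high order along unstable leaves.

\begin{lemma}\label{lem:prop}
  Let $Q$ be smooth.
  \begin{itemize}
  \item[a)] If $T_1^Q=0$, then $\theta_Q$ is smooth along $W^u$ and
    $K_Q\in\R m^+$.
  \item[b)] If $\sigma_1=0$, then $E^{cs}$ is smooth and
    $K_{J^u}\in\R m^+$.
  \end{itemize}
  Suppose in addition that $h$ exchanges the SRB measures.
  \begin{itemize}
  \item[c)] If $T_1^Q\in\R u$, then $K_Q\in\R m^++\R m^-$.
  \item[d)] If $d\sigma_1/dx\in\R u$, then $K_{J^u}\in\R m^++\R m^-$.
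  \end{itemize}
\end{lemma}

\begin{proof}
  Put $\mu_t(z)=\exp\bigl(-\int_0^tJ^s(\varphi^{t'}z)\,dt'\bigr)$ and
  \[
    n_z(x)=\exp\int_{-\infty}^0
    \bigl[J^s(\varphi^tz)-J^s(\varphi^t\Phi_z(x))\bigr]\,dt .
  \]
  Fix a smooth vector field $Z$ transverse to $E^{cu}$. Let $Z_z(x)$
  be the positive multiple of $Z$ at $\Phi_z(x)$ whose class in
  $TM/E^{cu}$ has norm $n_z(x)$. It is smooth in $x$, uniformly in
  $z$, and
  \[
    D\varphi^tZ_z(x)-\mu_t(z)\,Z_{\varphi^tz}\bigl(\lambda_t(z)x\bigr)
    \in E^{cu}.
  \]
  Define continuous functions $\fb_z$ and $\fs_z$ by
  \[
    \fb_z(x)=\theta_Q\bigl(Z_z(x)\bigr),\qquad
    Z_z(x)+\fs_z(x)\,\Phi_z'(x)\in E^{cs}.
  \]
  We use \eqref{eq:affine}, \eqref{eq:theta}, the invariance of
  $E^{cs}$, and the smoothness of $\theta_Q|_{E^{cu}}$ along $W^u$.
  They give
  \begin{equation}\label{eq:rec}
    \mu_t\,\fb_{\varphi^tz}(\lambda_tx)\equiv\fb_z(x),\qquad
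    \mu_t\,\fs_{\varphi^tz}(\lambda_tx)\equiv\lambda_t\,\fs_z(x),
  \end{equation}
  where $\equiv$ means that the difference is smooth in $x$, uniformly
  for $z\in M$ and bounded $t$ and $x$.

  In cases c) and d) we have $\bar J^u\sim J^s$. So $\bar\ell$ can be
  multiplied by a positive continuous function to give a measure $\nu$
  on unstable leaves whose Jacobian under $\varphi^t$ is $1/\mu_t$.
  Put
  \[
    U_z(x)=\int_0^xn_z\,d(\Phi_z^*\nu),\qquad
    V_z(x)=\int_0^xU_z(x')\,dx'.
  \]
  These satisfy the first and second relation of \eqref{eq:rec}
  exactly. The measures $dU_p$ and $du$ have a continuous positive
  ratio, and the return map multiplies both by $e^\beta$. So the ratio
  is constant. In cases a) and b) put $U_z=V_z=0$.

  Near $p$, the vector $Z_p$ projects to a constant multiple of
  $\partial_\eta$ modulo $\partial_\xi$, again because the ratio is
  continuous and invariant. Hence, up to scaling and adding smooth
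  functions, $\fb_p$ is $T_1$ and $\fs_p$ is $\sigma_1$. In each of
  the four cases the hypothesis therefore provides a constant $c$ for
  which $w_p$ is smooth near $0$, where
  \[
    w_z=\fb_z-cU_z\ \text{ in a), c)},\qquad
    w_z=\fs_z-cV_z\ \text{ in b), d)}.
  \]
  By \eqref{eq:rec} at $p$, the function $w_p$ is smooth on $\R$. For
  $z\in W^u(p)$, the function $w_z$ is obtained from $w_p$ by an
  affine change of variable, a constant factor, and the addition of an
  affine function. So
  \[
    M_k(z)=\sup_{|x|\le1}|w_z^{(k)}(x)|
  \]
  is finite and locally bounded on $W^u(p)$.

  Choose a multiple $t_0$ of the period of $p$ such that
  $\lambda_t\ge2$ on $M$ for all $t\ge t_0$. For every large $k$,
  \eqref{eq:rec} gives
  \[
    M_k(\varphi^{t_0}z)\le\tfrac12M_k(z)+C_k .
  \]
  For $z\in W^u(p)$ we have $\varphi^{-nt_0}z\to p$, so $M_k(z)\le
  2C_k$. Using \eqref{eq:rec} for $t_0\le t\le2t_0$ then bounds $M_k$
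  on the dense leaf $W^{cu}(p)$. The functions $w_z$ depend
  continuously on $z$ in the uniform norm. By the Arzel\`a--Ascoli
  theorem they are all smooth, with uniform bounds.

  In case a) this says that $\theta_Q$ is smooth along $W^u$. In case
  c) it says that the coefficients of $\theta_Q$ are
  $(\ell+\bar\ell)$-Lipschitz. Lemma~\ref{lem:srb} applies in both
  cases. In case b), $E^{cs}$ is smooth along $W^u$ and along
  $W^{cs}$, hence smooth, and we apply Lemmas~\ref{lem:jac}
  and~\ref{lem:srb}. In case d), $\fs_z'$ is
  $(\ell+\bar\ell)$-Lipschitz. In any flow box the slope $s$ at
  $\Phi_z(x)$ is a uniformly smooth function of $x$ and $\fs_z(x)$, so
  $D_us$ is $(\ell+\bar\ell)$-Lipschitz too. By \eqref{eq:jac} so is
  $\vartheta(D_s)$ for $Q=J^u$, and Lemma~\ref{lem:srb} applies.
\end{proof}

By Lemmas~\ref{lem:vanish} and~\ref{lem:prop}, the condition $T_1^Q=0$
is equivalent to the smoothness of $\theta_Q$ along $W^u$. In
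particular it does not depend on the good point $p$.

\begin{lemma}\label{lem:onesided}
  Let $Q$ be smooth with $T_1^Q=0$.
  \begin{itemize}
  \item[a)] If $R_1^Q=0$, then $Q\sim\omega(X)$ for some $\omega$.
  \item[b)] If $R_1^Q\ne0$, then $\sigma_1=0$ and $\varphi$ has no
    global section. Moreover, every smooth $P$ with $T_1^P=0$
    satisfies $P\sim aJ^u+\omega(X)$ for some $a\in\R$ and some
    $\omega$.
  \end{itemize}
\end{lemma}

\begin{proof}
  By Lemma~\ref{lem:prop}, $K_Q\in\R m^+$. In case a) also $K_Q\in\R
  m^-$, so $K_Q=0$ and \eqref{eq:flat} applies.

  In case b), Lemma~\ref{lem:vanish} gives $\sigma_1=0$, so
  $K_{J^u}\in\R m^+$. By \eqref{eq:expansion} $\Delta_Q\neq0$, so
  $K_Q$ is a nonzero multiple of $m^+$. By \eqref{eq:exact}, every
  $\omega(X)$ has zero average for $m^+$. This excludes a global
  section. It also excludes $J^u\sim\omega(X)$, so $K_{J^u}\ne0$.
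  Since $K_P\in\R m^+$, we have $K_{P-aJ^u}=0$ for some $a$.
\end{proof}

\section{Regularity of the strong foliations}

We call a foliation Lipschitz if its local holonomies between smooth
transversals are Lipschitz. Every $C^1$ foliation has this property.

\begin{theorem}\label{thm:strong}
  Let $\varphi$ be a dissipative $C^\infty$ transitive Anosov flow on
  a closed three-manifold. Assume that it is not a constant roof
  suspension. The following are equivalent:
  \begin{enumerate}
  \item The foliation $W^s$ is Lipschitz.
  \item The bundle $E^s$ is $C^\infty$.
  \item The bundle $E^{cs}$ is $C^\infty$, and $1\sim aJ^u+\omega(X)$
    for some $a\in\R$ and some closed one-form $\omega$.
  \end{enumerate}
\end{theorem}

\begin{rem}
  The hypothesis of dissipation cannot be dropped. Contact flows have
  $C^1$ strong foliations, and these are usually not $C^2$
  \cite{HurderK90}. In the proof, dissipation is what provides
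  periodic orbits without resonances of low order.
\end{rem}

\begin{proof}
  Assume (1). By \eqref{eq:signs} there is a good point with
  $\beta<\alpha$. For fixed $y$, the number $\Delta_1(x,y)$ is, up to
  sign, the time that separates $W^u(y)$ from the image of $x$ under
  the strong stable holonomy to $W^{cu}(y)$. So $|\Delta_1(x,y)|\le
  C|x|$. By invariance under $F$,
  \[
    \Delta_1(x_n,y_n)=\Delta_1(x_{2n},y)=O(e^{-2n\alpha}).
  \]
  The term $T_1^1(x)\,y$ of \eqref{eq:expansion} decays like
  $e^{-2n\beta}$, so $T_1^1=0$. Since $\varphi$ is not a constant roof
  suspension, we are in case b) of Lemma~\ref{lem:onesided} with
  $Q=1$. That lemma and Lemma~\ref{lem:prop}~b) give (3).

  Assume (3). Then $J^u$ is smooth, and by Lemma~\ref{lem:jac} so is
  $\theta_{J^u}|_{E^{cs}}$. We have $1=aJ^u+\omega(X)+Xf$ with $f$
  smooth, and hence $\theta_1=a\theta_{J^u}+\omega+df$. So
  $\theta_1|_{E^{cs}}$ is smooth. Its kernel is $E^s$, which gives
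  (2). Clearly (2) implies (1).
\end{proof}

\section{Conjugacies that exchange the SRB measures}

\begin{theorem}\label{thm:swap}
  Let $\varphi$ and $\bar\varphi$ be dissipative $C^\infty$ transitive
  Anosov flows on closed three-manifolds. Let $h$ be a conjugacy that
  exchanges the SRB measures. Then $\varphi$ has no global section,
  and one of the following holds, for suitable constants and closed
  one-forms:
  \begin{enumerate}
  \item The four weak foliations of the two flows are $C^\infty$, and
    \[
      1\sim a_1J^u+a_2J^s+\omega(X).
    \]
  \item After reversing time if necessary, $E^s$ is $C^\infty$, and
    \[
      1\sim a_1J^u+\omega_1(X),\qquad J^s\sim a_2J^u+\omega_2(X).
    \]
  \end{enumerate}
\end{theorem}

\begin{rem}\label{rem:examples}
  Take two different marked hyperbolic structures on a closed surface,
  with length functions $l_1$ and $l_2$. Ghys \cite{Ghys92} constructs
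  a flow with smooth weak foliations, orbit equivalent to the geodesic
  flow, whose multipliers are $e^{l_1}$ and $e^{-l_2}$. Here $J^u$ and
  $J^s$ are smooth. So for $a_1>0$ and $a_2\ge0$ a smooth time change
  has periods $a_1l_1+a_2l_2$. The flow built from the same two
  structures in the opposite order can be given the same periods. The
  resulting conjugacy exchanges the SRB measures. An example of this
  kind, credited to Ceki\'c and Paternain, is in \cite{GLRH25}.

  When $a_2>0$, neither strong foliation is Lipschitz. This follows
  from Theorem~\ref{thm:strong}, because $l_1$ and $l_2$ are not
  proportional and are unchanged by reversing a geodesic, while
  cohomology classes change sign. So the last part of
  \cite[Question~2.8]{GLRH25} has a negative answer.
\end{rem}

\begin{proof}
  Fix a good point. We have $\bar\alpha=\beta$ and $\bar\beta=\alpha$.
  Let $\mathcal S$ be the two-dimensional space spanned by $1$ and
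  $\dv X$. Since $\dv X\sim-\dv\bar X$, each $Q\in\mathcal S$ is
  cohomologous to a smooth function $\bar Q$ for the second flow, and
  \[
    \Delta_Q(x,y)=\bar\Delta_{\bar Q}\bigl(u(x),v(y)\bigr).
  \]
  We compare the terms \eqref{eq:expansion} on the two sides. The
  exponents $2\beta$ and $2\alpha$ give $T_1(x)\,y=-\bar R_1(v)\,u$
  and $-R_1(y)\,x=\bar T_1(u)\,v$. So there are constants $a$ and $b$,
  depending linearly on $Q$, with
  \begin{equation}\label{eq:first}
    T_1=a\,u,\qquad \bar R_1=-a\,y,\qquad
    R_1=b\,v,\qquad \bar T_1=-b\,x .
  \end{equation}
  By Lemma~\ref{lem:prop}~c), $K_Q\in\R m^++\R m^-$ for all
  $Q\in\mathcal S$.

  Suppose first that $ab=0$ on all of $\mathcal S$. After reversing
  time if necessary, $a=0$ on $\mathcal S$. If also $b=0$ on $\mathcal
  S$, then by Lemma~\ref{lem:onesided}~a) both $1$ and $\dv X$ are
  cohomologous to functions of the form $\omega(X)$. Then there is a
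  global section and $\dim H^1(M,\R)=1$. So $\dv X$ is cohomologous to
  a constant, contrary to \eqref{eq:signs}. Hence
  Lemma~\ref{lem:onesided}~b) applies. It shows that there is no
  global section and that $\sigma_1=0$. Applied to $P=1$ and $P=\dv
  X$, it gives the two relations in (2). Finally $E^s$ is smooth by
  Lemma~\ref{lem:prop}~b) and Theorem~\ref{thm:strong}.

  From now on fix $Q\in\mathcal S$ with $ab\ne0$. The exponent
  $2\alpha+2\beta$ gives
  \[
    x\,T_1\,\upsilon_1-y\,R_1\,\sigma_1
    =u\,\bar T_1\,\bar\upsilon_1-v\,\bar R_1\,\bar\sigma_1 .
  \]
  By \eqref{eq:first} this reads
  $xu\,(a\upsilon_1+b\bar\upsilon_1)=yv\,(b\sigma_1+a\bar\sigma_1)$.
  Separating variables, we find a constant $\kappa$ such that
  \[
    b\,\sigma_1(x)+a\,\bar\sigma_1(u)=\kappa\,xu,\qquad
    a\,\upsilon_1(y)+b\,\bar\upsilon_1(v)=\kappa\,yv .
  \]
  The functions $\sigma_1$ and $\bar\sigma_1$ are $C^1$ in their own
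  variables, and $u$ is monotone and continuous. So the first identity
  gives an equality of measures,
  \[
    \Bigl(b\,\frac{d\sigma_1}{dx}-\kappa u\Bigr)dx
    =\Bigl(\kappa x-a\,\frac{d\bar\sigma_1}{du}\Bigr)du .
  \]
  Almost every point for $dx$ is forward generic for $m^+$, and almost
  every point for $du$ is forward generic for $\bar m^+=m^-$. Thus
  $dx$ and $du$ are mutually singular. Both have full support, so both
  continuous densities vanish. The second identity is treated in the
  same way, and we obtain
  \begin{equation}\label{eq:second}
    \frac{d\sigma_1}{dx}=\frac\kappa b\,u,\qquad
    \frac{d\bar\sigma_1}{du}=\frac\kappa a\,x,\qquad
    \frac{d\upsilon_1}{dy}=\frac\kappa a\,v,\qquad
    \frac{d\bar\upsilon_1}{dv}=\frac\kappa b\,y .
  \end{equation}

  We claim that $\kappa=0$. Suppose not. Then neither $\sigma_1$ nor
  $\upsilon_1$ is identically zero. By \eqref{eq:first} there is a
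  nonzero $Q_0\in\mathcal S$ with $T_1^{Q_0}=0$. Since $\sigma_1\ne0$,
  Lemma~\ref{lem:onesided} shows that $Q_0\sim\omega_0(X)$ for some
  closed $\omega_0$. By \eqref{eq:signs}, a nonzero element of
  $\mathcal S$ cannot have zero average for both $m^+$ and $m^-$. So
  the elements of $\R m^++\R m^-$ that annihilate $\omega_0(X)$ form a
  line. This line contains $K_Q$, by \eqref{eq:exact}. It also
  contains $K_{J^u}$, by \eqref{eq:exact}, \eqref{eq:second} and
  Lemma~\ref{lem:prop}~d). We have $K_Q\ne0$ because $\Delta_Q\ne0$.
  Hence $K_{J^u}=cK_Q$ for some $c$, and by \eqref{eq:flat}
  \[
    J^u\sim cQ+\omega(X).
  \]
  The right side is smooth. Lemma~\ref{lem:vanish}~b) now gives
  $\sigma_1(x)\upsilon_1(y)=0$ for all $x,y$, a contradiction.

  So $\kappa=0$. The four slopes in \eqref{eq:second} vanish at the
  origin, hence identically. By Lemma~\ref{lem:prop}~b) the four weak
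  foliations are smooth, $K_{J^u}\in\R m^+$, and $K_{J^s}\in\R m^-$.

  Suppose there were a global section. Then \eqref{eq:exact} would
  force $K_{J^u}=K_{J^s}=0$. As $\dim H^1(M,\R)=1$, we would get
  $J^u\sim cJ^s$, which by \eqref{eq:pressure} contradicts
  dissipation. So there is no global section. Since $J^u$ and $J^s$
  have positive averages, \eqref{eq:flat} then shows that $K_{J^u}$
  and $K_{J^s}$ are nonzero. They therefore span $\R m^++\R m^-$,
  which contains $K_1$. The relation in (1) follows from
  \eqref{eq:flat}.
\end{proof}

\section{Smoothness of conjugacies}

\subsection{Recovering the multipliers}

In this section $T_1$ and $R_1$ refer to the cocycle $Q=1$. The
following lemma is a form of the dichotomy in \cite{GLRH25}. With the
expansions at hand its proof is short.

\begin{lemma}\label{lem:recover}
  Let $\varphi$ be dissipative and conjugate to $\bar\varphi$. If
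  $R_1\ne0$, then $J^u\sim\bar J^u$ or $J^u\sim\bar J^s$. If
  $T_1\ne0$, then $J^s\sim\bar J^u$ or $J^s\sim\bar J^s$.
\end{lemma}

\begin{proof}
  It suffices to prove the first statement. At every good point, the
  exponent $2\alpha$ occurs in the expansion of $\Delta_1(x_n,y_n)$
  for suitable $x,y$.

  If $\bar\varphi$ is dissipative, this exponent must also occur in
  the expansion of $\bar\Delta_1$. So
  $\alpha=i\bar\alpha+j\bar\beta$ with integers $0\le i,j\le C_0$.
  Since the point is good, $J^u\sim i\bar J^u+j\bar J^s$, and
  \eqref{eq:pressure} applies.

  If $\bar\varphi$ preserves volume, then $\bar\alpha=\bar\beta$. The
  loop that defines the corresponding value of $\bar\Delta_1$ has
  length $O(e^{-n\bar\alpha})$. By Theorem~\ref{thm:known}~c), the
  integral of $\bar\theta_1$ over it is
  $O(e^{-(2-\epsilon)n\bar\alpha})$ for every $\epsilon>0$. Hence
  $\alpha\ge\bar\alpha$ at all good points. By density, $\int
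  J^u\ge\int\bar J^u$ for all invariant measures. The entropy of $m^+$
  equals $\int J^u\,dm^+$, and the pressure of $-\bar J^u$ is zero. So
  $m^+$ is also the equilibrium state of $-\bar J^u$, and $J^u\sim\bar
  J^u$.
\end{proof}

\subsection{Main theorem and its consequences}

\begin{theorem}\label{thm:main}
  Let $\varphi$ and $\bar\varphi$ be $C^\infty$ transitive Anosov
  flows on closed three-manifolds, and let $h$ be a homeomorphism
  satisfying \eqref{eq:conj}. Then $h$ is a $C^\infty$ diffeomorphism,
  unless one of the following holds:
  \begin{enumerate}
  \item Both flows are constant roof suspensions.
  \item Each flow has a $C^\infty$ strong foliation, stable or
    unstable.
  \item The four weak foliations are $C^\infty$, and $h$ exchanges the
    SRB measures.
  \end{enumerate}
  Moreover, if $h$ is not a $C^\infty$ diffeomorphism, then each flow
  satisfies a relation
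  \begin{equation}\label{eq:relation}
    1\sim a_1J^u+a_2J^s+\omega(X)
  \end{equation}
  with $a_1,a_2\in\R$ and $\omega$ a closed one-form.
\end{theorem}

\begin{rem}
  None of the three alternatives can be omitted. The first was
  discussed in the introduction. The flow of
  Remark~\ref{rem:examples} with periods $l_1$ is conjugate to the
  geodesic flow of the first hyperbolic structure, and this pair
  satisfies only (2). The pairs of that remark with $a_2>0$ satisfy
  only (3).
\end{rem}

\begin{proof}
  Assume that $h$ is not a smooth diffeomorphism. If both flows
  preserve volume, Theorem~\ref{thm:known}~b) gives (1). In case (1)
  the relation \eqref{eq:relation} holds with $a_1=a_2=0$. So we may
  assume that $\varphi$ is dissipative and that neither flow is a
  constant roof suspension. By Lemma~\ref{lem:onesided}~a), $T_1$ and
  $R_1$ do not both vanish.

  Suppose that $T_1\ne0$ and $R_1\ne0$. By Lemma~\ref{lem:recover},
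  each of $J^u$, $J^s$ is cohomologous to one of $\bar J^u$, $\bar
  J^s$. Since $J^u\not\sim J^s$, the flow $\bar\varphi$ is
  dissipative. By Theorem~\ref{thm:known}~a) the matching cannot be
  $J^u\sim\bar J^u$ and $J^s\sim\bar J^s$. So $h$ exchanges the SRB
  measures. Alternative (2) of Theorem~\ref{thm:swap} is impossible:
  if $E^s$ were smooth, then $\theta_1$ would be smooth along $W^u$
  and $T_1$ would vanish, and similarly for $E^u$ and $R_1$. We obtain
  (3), and \eqref{eq:relation} for both flows. We also note that $\bar
  T_1\neq0$ and $\bar R_1\neq0$, by \eqref{eq:first}.

  Suppose now that exactly one of $T_1$, $R_1$ vanishes. Reversing
  time, we may take $T_1=0$. By Lemma~\ref{lem:onesided}~b),
  Lemma~\ref{lem:prop}~b) and Theorem~\ref{thm:strong}, the bundle
  $E^s$ is smooth and $1\sim a_1J^u+\omega(X)$. It remains to treat
  $\bar\varphi$.

  If $\bar\varphi$ is dissipative, then $\bar T_1$ and $\bar R_1$ are
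  not both nonzero. Otherwise the previous case, applied to $h^{-1}$,
  would give $T_1\ne0$. So exactly one of them vanishes, and the
  argument just given applies to $\bar\varphi$.

  If $\bar\varphi$ preserves volume, Lemma~\ref{lem:recover} gives
  $J^u\sim\bar J^u$. So \eqref{eq:relation} holds for $\bar\varphi$.
  By Theorem~\ref{thm:known}~a), $h$ and $h^{-1}$ are smooth along the
  weak unstable foliations. Consider the local projection along $\bar
  W^s$ onto a fixed weak unstable leaf. It is conjugate by $h$ to the
  corresponding projection for $\varphi$, which is smooth. So it is
  smooth along $\bar W^{cu}$, and a local diffeomorphism on each leaf.
  It is constant along $\bar W^s$. By Journ\'e's lemma it is a smooth
  submersion, and therefore $\bar W^s$ is smooth. In both cases we
  have (2).
\end{proof}

\begin{cor}\label{cor:topology}
  Let $M$ be a closed three-manifold that is not finitely covered by a
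  circle bundle or a torus bundle, for instance a hyperbolic manifold.
  Every conjugacy between a $C^\infty$ transitive Anosov flow on $M$
  and another $C^\infty$ Anosov flow is a $C^\infty$ diffeomorphism.
\end{cor}

\begin{proof}
  In case (1) of Theorem~\ref{thm:main}, $M$ is a torus bundle. In
  cases (2) and (3) a weak foliation is smooth, and
  Theorem~\ref{thm:known}~d) applies.
\end{proof}

\begin{cor}\label{cor:generic}
  On any closed three-manifold, the space of $C^\infty$ transitive
  Anosov flows contains a $C^1$-open and $C^\infty$-dense set
  $\mathcal U$ with the following property. Every conjugacy between a
  flow in $\mathcal U$ and any $C^\infty$ Anosov flow is a $C^\infty$
  diffeomorphism. In particular, no such conjugacy exchanges the SRB
  measures.
\end{cor}

\begin{proof}
  Regard the period, $\alpha$ and $\beta$ as functions on the set of
  periodic orbits. Let $\mathcal U$ consist of the flows for which
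  these three functions are linearly independent modulo the functions
  given by classes in $H^1(M,\R)$. Such flows are dissipative and do
  not satisfy \eqref{eq:relation}, so Theorem~\ref{thm:main} applies
  to them. A smooth conjugacy sends $m^+$ to $\bar m^+$, and hence
  does not exchange the SRB measures.

  Independence is detected on finitely many orbits. Under a
  $C^1$-small perturbation their homology classes are unchanged and
  their periods and multipliers change little. So $\mathcal U$ is
  open. For density, take $\dim H^1(M,\R)+3$ distinct periodic orbits.
  Their periods and multipliers can be varied independently by
  $C^\infty$-small perturbations supported near them, and almost every
  such variation gives independence.
\end{proof}

\end{document}
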